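\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\alg{\operatorname{alg}}
\def\Der{\operatorname{Der}}
\def\Const{\operatorname{Const}}
\def\End{\operatorname{End}}
\def\ord{\operatorname{ord}}
\def\CC{\mathbb C}
\def\QQ{\mathbb Q}
\def\PP{\mathbb P}
\def\GG{\mathbb G}
\def\F{\mathcal F}
\def\OO{\mathcal O}
\def\fa{\mathfrak a}
\def\fg{\mathfrak g}
\def\fv{\mathfrak v}
\def\fm{\mathfrak m}

\title[Deciding orthogonality to the constants]{Deciding orthogonality to the constants for differential-algebraic varieties of dimension one}
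\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By theorems of Hrushovski and of Freitag and Moosa, a strongly minimal set of dimension one in $\operatorname{DCF}_{0,m}$ is either nonorthogonal to the constants or $\aleph_0$-categorical. It is shown here that there is an algorithm deciding which. The coefficients may lie in any finitely generated ordinary or partial differential field that is presented over its constants, so there is no restriction on the dimension of the underlying system of vector fields. The algorithm comes from a criterion that extends that of Rosenlicht and Hrushovski--Itai from constant to arbitrary coefficients. It reduces the question to linear algebra, to the reduction of abelian integrals, and to the algebraic integrability of foliations on surfaces, for which a decision procedure is included. As applications, the algebraic relations between generic solutions of two $\aleph_0$-categorical equations of dimension one are bounded explicitly and computed, and it is decided whether a triangular system of any length is orthogonal to the constants at every step.
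\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
First order algebraic differential equations come in two kinds. This was proved by Hrushovski~\cite{Hr} for ordinary equations with constant coefficients, and in general by Freitag and Moosa, as a consequence of their finiteness theorem on differential-algebraic hypersurfaces.

\begin{theorem}[{Freitag--Moosa \cite[Theorem 6.2]{FM}}]\label{fm}
In $\operatorname{DCF}_{0,m}$, a strongly minimal set of dimension one is either nonorthogonal to the constants or $\aleph_0$-categorical.
\end{theorem}

\noindent
In the ordinary case the equations of the first kind are the classical ones. They arise by an algebraic substitution from an equation without movable branch points, that is, from a Riccati equation, a Weierstrass equation, or $z'=0$; see~\cite{JM,KRS}. Those of the second kind are geometrically trivial~\cite[Lemma 2.23]{NP}, and define new transcendental functions. Theorem~\ref{fm} does not say how to tell, of a given equation, which kind it is. The difficulty is that the degree of the substitution is not given, and it is already present in Painlev\'e's Stockholm lectures~\cite{Pa}.

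For constant coefficients there is a good answer. Let us call a nonzero rational $1$-form {\em reducible} if it is the pull-back, by a rational map, of an invariant form on $\GG_a$, on $\GG_m$, or on an elliptic curve.

\begin{theorem}[Rosenlicht \cite{Ro}, Hrushovski--Itai \cite{HI}]\label{hi}
Let $\eta$ be a nonzero rational $1$-form on a curve over the constants. The equation $\eta(y')=1$ is nonorthogonal to the constants if and only if $\eta$ is reducible.
\end{theorem}

\noindent
See also~\cite{NPT}. For nonconstant coefficients there are classifications~\cite{JM,KRS}, constructions of examples~\cite{DF}, and bounds on the number of solutions needed to witness an algebraic relation~\cite{FLLN}, but we know of no decision procedure. Here the coefficients satisfy differential equations of their own. If they generate a differential field of transcendence degree $n$, then we are asking about vector fields on a variety of dimension $n+1$, and $n$ may even be infinite.

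We answer the question in the generality of Theorem~\ref{fm}. Fix commuting derivations $\Delta=\{\delta_1,\dots,\delta_m\}$ and an algebraically closed $\Delta$-field $K$ of characteristic zero with constant field $k$. A {\em $\Delta$-curve} over $K$ is a smooth projective curve $C$ over $K$ together with an extension of $\Delta$ to commuting derivations of $K(C)$. Up to interdefinability these are the types of dimension one over $K$. We call $K$ {\em explicit} if it is the algebraic closure of a finitely generated $\Delta$-field, given computably over its constants; see~$\S$\ref{review}.

\begin{customthm}{A}
There is an algorithm which, given an explicit $\Delta$-field $K$ and a $\Delta$-curve over $K$, decides whether that $\Delta$-curve is orthogonal to the constants.
\end{customthm}

\noindent
This appears as Theorem~\ref{algorithm} below. It decides which alternative of Theorem~\ref{fm} holds.

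The algorithm rests on an extension of Theorem~\ref{hi} in which no computability is assumed. The derivations $\Delta$ have finitely many poles on $C$, forming a divisor $P$. Consider the $k$-derivations of $K(C)$ that preserve $K$ and have poles bounded by $P$. Let $\fg$ be the largest space of such derivations that is closed under bracketing with~$\Delta$, and let $\fv\subseteq\fg$ consist of those that vanish on $K$. So $\fv$ is a finite dimensional space of rational vector fields on $C$.

\begin{customthm}{B}
The $\Delta$-curve $C$ is nonorthogonal to the constants if and only if one of the following holds:
\begin{itemize}
\item[(i)] $\dim_K\fv\geq 2$;
\item[(ii)] $\dim_K\fv=1$ and the $1$-form dual to a generator of $\fv$ is reducible;
\item[(iii)] $\fv=0$, every $k$-derivation of $K$ extends to an element of $\fg$, and some element of $K(C)\setminus K$ is killed by $\fg$.
\end{itemize}
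\end{customthm}

\noindent
This is Theorem~\ref{criterion}. The point is in~(iii). An unknown first integral of $\Delta$ cuts out a foliation of codimension one, and we show that this foliation can be recovered from the poles of $\Delta$ by linear algebra, without knowing the first integral or its degree. The idea is the familiar one that a branched cover is deformed by moving its branch points. In this way a problem of arbitrary codimension becomes one of codimension one, and then, in~$\S$\ref{partial}, a sequence of problems on surfaces.

On a surface one has to decide whether a foliation has a rational first integral. This is Poincar\'e's problem~\cite{Po}. Lins Neto~\cite{LN} showed that local data do not bound the degree of the first integral, and the published solutions that we know of need extra information, such as a bound on the genus of the leaves~\cite{Pe,GM,PS}; see also~\cite{LT}. As we need the general case, we prove it in~$\S$\ref{surfaces}. The argument has the shape that Painlev\'e predicted~\cite[pp.~216--217]{Pa}, as recalled in~\cite{PS}: either the degree is bounded or one is led to the periods of an abelian integral.

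Once an equation is known to be of the second kind, its poles also make the finiteness in Theorem~\ref{fm} effective. The following is part of Theorem~\ref{relations}.

\begin{customthm}{C}
Suppose $K$ is the algebraic closure of a finitely generated $\Delta$-field, and $C$ is a $\Delta$-curve over $K$ that is orthogonal to the constants. Then at most $\deg P$ generic solutions of $C$ are algebraic over $K$ and a given one. If $K$ is explicit and $C'$ is a second such $\Delta$-curve, then one can decide whether $C$ and $C'$ are orthogonal, and compute all algebraic relations between a generic solution of $C$ and one of $C'$.
\end{customthm}

\noindent
The use of poles here follows the use that Hrushovski and Itai~\cite{HI} make of the zeros of $\eta$; see~\cite{DF} for a nonconstant version. Since Theorem~A allows arbitrary coefficients it can be iterated, and in~$\S$\ref{applications} we apply it to triangular systems. We also work out the criterion for the Abel equations $y'=y^3+a$.

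Two limitations should be noted. The constant field of $K$ is part of the input; we do not give an algorithm to find it, which would amount to finding the first integrals of an arbitrary vector field. And in cases (i) and (ii) we do not decide whether a new constant appears already in $K(C)$, rather than after a base extension.

\bigskip
\section{First integrals on surfaces}\label{surfaces}

\noindent
Let $X$ be a smooth complex projective surface with a very ample divisor $H$. By the degree of a curve we mean its intersection number with $H$. Let $\F$ be a foliation on $X$ with reduced singularities, $K_\F$ its canonical bundle, and $N^*_\F\subseteq\Omega^1_X$ its conormal bundle. Our reference for these notions is~\cite{Br}.

Suppose $\F$ has a nonconstant rational first integral. A reduced singularity has at most two separatrices, which are smooth and transverse. So the first integral has no indeterminacy points, and by Stein factorisation $\F$ is tangent to a morphism $f:X\to B$ onto a smooth curve, with connected fibres. In local analytic co-ordinates, $f=u^a$ at a regular point of $\F$ and $f=u^av^b$ at a singular point, where the ratio of the eigenvalues is $-a/b$. The irreducible invariant curves are the components of the fibres. Writing $m_Z$ for the multiplicity of such a curve $Z$ in its fibre, we have
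\begin{equation}\label{conormal}
N^*_\F=f^*K_B+\sum_Z(m_Z-1)Z.
\end{equation}
Let $N$ be the degree of a fibre.

The following lemma says that a fibre cannot split into two large pieces that meet in only a few points. It was suggested by Zhang's inequality for the admissible dualising sheaf~\cite{Zh}, but we give a direct proof.

\begin{lemma}\label{hodge}
If $Z$ is a component of a reducible fibre then
$$(Z\cdot H)\Big(1-\frac{m_Z\,Z\cdot H}{N}\Big)\ \leq\ m_Z(-Z^2)\Big(K_\F\cdot H+\frac{H^2}{N}\Big).$$
\end{lemma}

\begin{proof}
Let $b=f(Z)$. Choose a smooth $\Gamma\in|H|$ that avoids the singular points of $\F$ and is transverse to the support of $f^{-1}(b)$. The surface $X\times_B\Gamma$ is integral. Let $Y$ be the minimal resolution of its normalisation, with projections $p:Y\to X$ and $q:Y\to\Gamma$. So $p$ has degree $N$. The diagonal lifts to a section $\Sigma\subset Y$ of $q$.

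We claim that $\Sigma^2=-K_\F\cdot H$. Near a point of $\Gamma$ the foliation is given by a holomorphic submersion $w$, and $f$ is a function of $w$. So $\{(x,z):w(x)=w(z)\}$ is a smooth local branch of $X\times_B\Gamma$ containing the diagonal, and it is identified with an open subset of $Y$. Hence $q$ is a submersion along $\Sigma$, and $dp$ identifies its vertical tangent bundle there with the tangent bundle of $\F$. The claim follows.

The $\QQ$-divisor $D:=\Sigma-\frac1Np^*H$ has degree zero on the fibres of $q$, and
$$D^2=-K_\F\cdot H-\frac{2H^2}{N}+\frac{NH^2}{N^2}=-\Big(K_\F\cdot H+\frac{H^2}{N}\Big).$$
For $z\in\Gamma\cap f^{-1}(b)$, let $e_z$ be the ramification index of $f|_\Gamma$ at $z$, and let $V_z$ be the part of $p^*Z$ lying in $q^{-1}(z)$. The $V_z$ are pairwise disjoint and $p_*V_z=e_zZ$. Put $d=Z\cdot H$. By the projection formula,
$$V_z^2=e_zZ^2<0\qquad\text{and}\qquad D\cdot V_z=\epsilon_z-\frac{e_zd}{N},$$
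where $\epsilon_z=1$ if $z\in Z$ and $\epsilon_z=0$ otherwise. By the Hodge index theorem, a $\QQ$-divisor of degree zero on the fibres of $q$ has nonpositive square. Applying this to $D-\sum_z\frac{D\cdot V_z}{V_z^2}V_z$ gives
$$\sum_z\frac{(D\cdot V_z)^2}{e_z}\leq(-Z^2)(-D^2).$$
Put $\alpha=m_Zd/N$. There are $d$ points $z$ on $Z$, each with $e_z=m_Z$, and the remaining $e_z$ add up to $N(1-\alpha)$. So the left-hand side is
$$\frac{d(1-\alpha)^2}{m_Z}+\frac{d^2(1-\alpha)}{N}=\frac{d(1-\alpha)}{m_Z},$$
as required.
\end{proof}

Let $s$ be the number of singular points of $\F$, and let $h\geq1$ be such that each eigenvalue ratio is $-a/b$ for some integers $1\leq a,b\leq h$. Set
$$\rho=h^s,\qquad \mu=170\rho,\qquad \tau=|K_\F\cdot H|+H^2,\qquad \nu=N^*_\F\cdot H,$$
$$A=4s\rho^2\mu\tau+|\nu|+1,\qquad M=(s+1)\mu A.$$
These numbers can be computed from $\F$ without knowing $f$. The next proof is a Riemann--Hurwitz count of the kind used by Poincar\'e and Painlev\'e, with the error terms controlled by Lemma~\ref{hodge}.

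\begin{proposition}\label{flat}
Suppose $N>M$. Then there are only finitely many irreducible invariant curves of degree at most $A$. If $D$ is their sum then $H^0\big(X,12(N^*_\F+D)\big)$ is one-dimensional. Write a generator as $a\omega^{\otimes12}$, where $\omega$ is a rational $1$-form defining $\F$ and $a\in\CC(X)$. Then the form $a^{1/12}\omega$, on a smooth projective model of $\CC(X)(a^{1/12})$, is the pull-back of an invariant form on $\GG_m$ or on an elliptic curve.
\end{proposition}

\begin{proof}
Components of a fibre meet only at singular points of $\F$, and the fibres are connected. So a fibre has at most $s+1$ components, and the ratio of the multiplicities of any two of them is at most $\rho$. For each $b\in B$ choose a component of $f^{-1}(b)$ that maximises $m_Z\,Z\cdot H$. Call it {\em principal}, and let $m_b$ be its multiplicity. Call $b$ {\em shallow} if $m_b\leq\mu$, and {\em deep} otherwise.

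Let $Z$ be a nonprincipal component over a shallow point, meeting the other components in $s_Z$ points. Then $m_Z\,Z\cdot H\leq N/2$, and
$$m_Z(-Z^2)=\sum_{Z'\neq Z}m_{Z'}\,Z\cdot Z'\leq\rho\mu s_Z,$$
the sum being over the same fibre. By Lemma~\ref{hodge}, $Z\cdot H\leq2\rho\mu\tau s_Z$. Since $\sum s_Z\leq2s$,
\begin{equation}\label{small}
\text{the degrees of all such $Z$ add up to at most }4s\rho\mu\tau.
\end{equation}

Let $r_b$ be the degree of the reduced fibre over $b$, let $e$ be the number of deep points, and put
$$\chi=2g(B)-2+e+\sum_{b\text{ shallow}}\Big(1-\frac1{m_b}\Big).$$
Taking degrees in~(\ref{conormal}) gives
$$\nu=\chi N-\sum_{b\text{ deep}}r_b+\sum_{b\text{ shallow}}\ \sum_{Z\subseteq f^{-1}(b)}\Big(\frac{m_Z}{m_b}-1\Big)Z\cdot H.$$
Principal components do not contribute to the last sum, and its coefficients are at most $\rho$ in absolute value. So by~(\ref{small}),
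\begin{equation}\label{balance}
\Big|\chi N-\sum_{b\text{ deep}}r_b\Big|<A.
\end{equation}
Note also that $r_b\leq\rho N/m_b\leq N/170$ when $b$ is deep.

Now $-\chi$ is the Euler characteristic of the orbifold $B$ with weight $m_b$ at the shallow points and $\infty$ at the deep points. Suppose $\chi<0$. The list of orbifolds of positive Euler characteristic shows that $\chi\leq-\min(\frac1{30},\frac1\mu)=-\frac1\mu$, so~(\ref{balance}) gives $N<\mu A$. Suppose $\chi>0$. Then $\chi\geq\frac1{42}$, so $e\leq\chi+2\leq85\chi$. Hence $\sum_{\text{deep}}r_b\leq\chi N/2$, and~(\ref{balance}) gives $N<84A$. Both conclusions contradict $N>M$. Therefore $\chi=0$.

By~(\ref{balance}), the components over deep points now have degree at most $A$. By~(\ref{small}), so do the nonprincipal components over shallow points. On the other hand, a principal component over a shallow point has degree at least $N/(s+1)\mu>A$. So $D$ is the sum of the finitely many curves of the first two kinds.

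As $\chi=0$, either $B$ is elliptic with all weights $1$, or $B=\PP^1$ and the weights other than $1$ are
$$(\infty,\infty),\quad(2,2,\infty),\quad(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad\text{or}\quad(2,3,6).$$
In each case the orbifold is the quotient of a group $G$, which is $\GG_m$ or an elliptic curve, by a cyclic group of automorphisms of order dividing $12$. This cyclic group acts faithfully on the line spanned by an invariant form $\eta_G$. So $\eta_G^{\otimes12}$ descends to a rational section $\theta_B$ of $12K_B$, of order $-12(1-\frac1{m_b})$ at a shallow point and $-12$ at a deep point. By~(\ref{conormal}), $\theta:=f^*\theta_B$ has order $12(\frac{m_Z}{m_b}-1)$ along a curve $Z$ over a shallow point, and $-12$ along a curve over a deep point, as a section of $12N^*_\F$. Hence $\theta\in H^0\big(X,12(N^*_\F+D)\big)$.

Any other section is $g\theta$, where $g\in\CC(X)$ has poles only along components of fibres. So $g\in\CC(B)$. But the orders just computed show that $g$ has no pole along any principal component. So $g$ is constant.

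Finally, in the compositum $\CC(X)\CC(G)$ we have $\eta_G=c\,\omega$, where $c^{12}$ is a constant multiple of $a$. As the Galois group of the compositum over $\CC(X)$ acts faithfully on~$c$, the compositum is $\CC(X)(a^{1/12})$. This proves the last statement.
\end{proof}

\begin{theorem}\label{poincare}
Let $k$ be the algebraic closure of an explicitly given finitely generated field of characteristic zero. There is an algorithm which, given a nonzero $k$-derivation of the function field of a surface over $k$, decides whether it kills an element not in $k$, and if so finds one.
\end{theorem}

\begin{proof}
It is enough to decide existence, as one can then search. The answer is unchanged by an embedding of $k$ into $\CC$. Compute a smooth projective model $X$ on which the associated foliation $\F$ has reduced singularities, using Seidenberg's theorem~\cite[Chapter~1]{Br}, and choose $H$. If at some singular point the eigenvalue ratio is not a negative rational number, answer no. Otherwise compute $A$ and $M$.

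The irreducible invariant curves of degree at most $M$ form a constructible subset of a Chow variety, which can be computed by elimination. If it is infinite then $\F$ has a first integral by Jouanolou's theorem~\cite{Jo}, and we answer yes. If it is finite then any first integral has $N>M$, so that Proposition~\ref{flat} applies. Compute $D$ and $H^0\big(X,12(N^*_\F+D)\big)$, and answer no unless this space is one-dimensional. Compute the form $\eta=a^{1/12}\omega$ on a smooth projective model $Y$, and answer no unless it is closed and has at most simple poles.

It remains to decide whether $\eta$ is reducible. Indeed, if $\F$ has a first integral then $\eta$ is reducible by Proposition~\ref{flat}. Conversely, if $\eta$ is reducible then the pull-back of $\F$ to $Y$ has a first integral, and some coefficient of its minimal polynomial is a nonconstant first integral on $X$. Reducibility of $\eta$ is decided by Lemmas~\ref{abel} and~\ref{lefschetz}.
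\end{proof}

\bigskip
\section{The partial case}\label{partial}

\noindent
Foliations of codimension one in higher dimension can be treated one variable at a time. Let $k$ be as in Theorem~\ref{poincare}.

\begin{proposition}\label{commuting}
Let $E$ be the algebraic closure of $k(x_1,\dots,x_n,y)$, where the $x_i$ and $y$ are algebraically independent. Suppose we are given commuting $k$-derivations $\xi_1,\dots,\xi_n$ of $E$ that extend $\partial/\partial x_1,\dots,\partial/\partial x_n$. Then one can decide whether some $\psi\in E\setminus k$ is killed by all the $\xi_i$, and if so find one.
\end{proposition}

\begin{proof}
Let $E_i$ be the common kernel of $\xi_1,\dots,\xi_i$, and let $k_i=k(x_{i+1},\dots,x_n)^{\alg}$. Then $E_i$ is algebraically closed and contains $k_i$. As $x_1,\dots,x_i$ are algebraically independent over $E_i$, its transcendence degree over $k_i$ is at most one. If $E_i=k_i$ for some $i$ then $E_n=k$.

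We try to find $\psi_i\in E_i\setminus k_i$ by induction, starting with $\psi_0=y$. Suppose $\psi_i$ has been found, so that $E_i=k_{i+1}(x_{i+1},\psi_i)^{\alg}$. By commutativity $\xi_{i+1}$ preserves $E_i$. Hence it restricts to a nonzero $k_{i+1}$-derivation of
$$k_{i+1}(x_{i+1},\psi_i,\xi_{i+1}\psi_i),$$
which is the function field of a surface over $k_{i+1}$. Taking coefficients of minimal polynomials, we see that $E_{i+1}\neq k_{i+1}$ if and only if this derivation kills an element not in $k_{i+1}$. Theorem~\ref{poincare} decides this, and provides $\psi_{i+1}$ if it exists.
\end{proof}

\bigskip
\section{Poles on differential-algebraic curves}\label{poles}

\medskip
\subsection{A review of dimension one}\label{review}
From now on $K$ is an algebraically closed $\Delta$-field of characteristic zero, $k=\Const(K)$ is its field of constants, $C$ is a $\Delta$-curve over~$K$, and $L=K(C)$. If $K'$ is an algebraically closed $\Delta$-field extending $K$ then $C$ is also a $\Delta$-curve over $K'$. We say $C$ is {\em nonorthogonal to the constants} if, for some such~$K'$, the field $K'(C)$ has a constant that is not in $K'$. This is the usual model-theoretic notion for the generic type of $C$.

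We use the following standard facts; see~\cite{Ko,Mc}. The theory $\operatorname{DCF}_{0,m}$ has quantifier elimination, and the differential closure of $K$ has constant field $k$. The existence of a new constant of a given degree on $C$ is a first order condition, so nonorthogonality is always witnessed over the differential closure. Over a differentially closed field, a finite dimensional vector space with commuting connections extending $\Delta$ has a basis of horizontal vectors. Finally, $K$ and $\Const(L)$ are linearly disjoint over $k$.

\begin{definition}
We say $K$ is {\em explicit} if it is the algebraic closure of a finitely generated $\Delta$-field, and is given as a computable $\Delta$-field together with a finite transcendence basis for $k$ over $\QQ$ and a computable transcendence basis $x_1,x_2,\dots$ (finite or infinite) for $K$ over $k$.
\end{definition}

For example, a finitely generated $\Delta$-field given by a characteristic set over its field of constants has an explicit algebraic closure; the transcendence basis is the one described in~\cite[$\S$5.2]{FM}. In an explicit field algebraic dependence is decidable, and finitely generated subfields can be presented by generators and relations.

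\medskip
\subsection{The polar divisor}
Let $\theta$ be a derivation of $L$ with $\theta(K)\subseteq K$, and let $x\in C(K)$. The {\em pole order} $n_x(\theta)$ is the least $n\geq0$ with $\theta(\OO_x)\subseteq\fm_x^{-n}$. It is zero for all but finitely many $x$. The derivation extends continuously to the completion $K((u))$ at $x$, where
$$\theta\Big(\sum a_ju^j\Big)=\sum\theta(a_j)u^j+\theta(u)\sum ja_ju^{j-1}.$$
So $n_x(\theta)=\max\big(0,-\ord\theta(u)\big)$ for any uniformiser $u$ of the completion. The {\em polar divisor} of $C$ is
$$P:=\sum_x\max_{\delta\in\Delta}n_x(\delta)\cdot x.$$
It is unchanged by extension of $K$. A {\em $\Delta$-morphism} $C\to C_0$ of $\Delta$-curves is a finite morphism that makes $K(C_0)$ a $\Delta$-subfield of $L$.

\begin{lemma}\label{degree}
If $\pi:C\to C_0$ is a $\Delta$-morphism and $C_0$ has a pole, then $\deg\pi\leq\deg P$.
\end{lemma}

\begin{proof}
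Suppose $\delta\in\Delta$ has a pole of order $n\geq1$ at $x_0\in C_0$, and let $x$ lie over $x_0$ with ramification index $r$. Choose uniformisers with $w=u^r$. From $\delta w=ru^{r-1}\delta u$ we get $n_x(\delta)=rn+r-1\geq r$. Now sum over $x$.
\end{proof}

The next lemma goes back to Fuchs and Poincar\'e; see~\cite{Bu} for a general version.

\begin{lemma}\label{polefree}
If $P=0$ then $C$ is nonorthogonal to the constants.
\end{lemma}

\begin{proof}
We may assume that $K$ is differentially closed. The co-ordinate ring of an affine open subset of $C$ is preserved by $\Delta$, so it admits a $\Delta$-homomorphism to~$K$. This gives a point $x$ such that $\Delta$ preserves $\fm_x$. Then $\Delta$ preserves $H^0\big(C,\OO(nx)\big)$, which therefore has a basis of constants. For large $n$ its dimension is at least two.
\end{proof}

Suppose now that $\Const(L)\neq k$. By linear disjointness, $\Const(L)=k(C_1)$ for a smooth projective curve $C_1$ over $k$, and we have a finite morphism $\varphi:C\to(C_1)_K$. Each $\xi\in\Der_k(K)$ has a unique extension $\xi^\varphi$ to $L$ that kills $k(C_1)$. We call it the {\em horizontal lift} of $\xi$. Each $\delta\in\Delta$ is the horizontal lift of its restriction to $K$.

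\begin{lemma}\label{horizontal}
Every horizontal lift has poles bounded by $P$. Moreover, no point in the support of $P$ lies over $C_1(k)$.
\end{lemma}

\begin{proof}
Let $x\in C(K)$ lie over $c\in C_1(K)$ with ramification index $r$. Choose $w\in k(C_1)$ such that $w-w(c)$ is a uniformiser at $c$. Then $u=(w-w(c))^{1/r}$ is a uniformiser of the completion at $x$, and
$$\xi^\varphi(u)=-\frac{\xi\big(w(c)\big)}{ru^{r-1}}.$$
If $c\in C_1(k)$ then $w(c)\in k$, and no horizontal lift has a pole at $x$. Otherwise $w(c)\notin k$. As $k$ is the full field of constants of $K$, some $\delta\in\Delta$ does not kill $w(c)$. So the coefficient of $x$ in $P$ is exactly $r-1$, and this bounds $n_x(\xi^\varphi)$ for every $\xi$.
\end{proof}

\medskip
\subsection{Derivations with bounded poles}
We return to an arbitrary $\Delta$-curve.

\begin{definition}
Let $\fa_0$ be the set of $k$-derivations of $L$ that preserve $K$ and have poles bounded by $P$. Put
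$$\fa_{j+1}=\{\theta\in\fa_j:[\delta,\theta]\in\fa_j\text{ for all }\delta\in\Delta\},\qquad\fg=\bigcap_j\fa_j,$$
$$\fv_j=\fa_j\cap\Der_K(L),\qquad\fv=\fg\cap\Der_K(L).$$
\end{definition}

Since $[\delta,a\theta]=\delta(a)\theta+a[\delta,\theta]$, these are all $K$-vector spaces. An element of $\fa_0$ is in $\fa_j$ exactly when its iterated brackets with $\Delta$ of length at most $j$ are in $\fa_0$. So $\fg$ contains every subset of $\fa_0$ that is closed under bracketing with $\Delta$. In particular $\Delta\subseteq\fg$. By Lemma~\ref{horizontal}, if $\Const(L)\neq k$ then $\fg$ contains all horizontal lifts.

\begin{lemma}\label{linear}
Let $r=\dim_KH^0\big(C,T_C(P)\big)$.
\begin{itemize}
\item[(a)] We have $\fv=\fv_r$, and the formation of $\fv$ commutes with extension of $K$.
\item[(b)] If $K$ is explicit, and $\xi$ is $0$ or some $\partial/\partial x_i$, then one can compute the (possibly empty) affine space of elements of $\fa_r$ that extend $\xi$.
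\end{itemize}
\end{lemma}

\begin{proof}
We have $\fv_0=H^0\big(C,T_C(P)\big)$, and $\fv_{j+1}$ is the kernel of the $K$-linear map
$$\fv_j\to\big(\Der_K(L)/\fv_j\big)^m,\qquad\theta\mapsto\big([\delta_1,\theta],\dots,[\delta_m,\theta]\big).$$
So the chain is constant from its first repetition on, and it commutes with extension of $K$. This proves~(a).

For~(b), choose one extension $\theta_0$ of $\xi$ to $L$. The others are $\theta_0+\vartheta$ with $\vartheta\in\Der_K(L)$. If $\theta_0+\vartheta\in\fa_0$ then the poles of $\vartheta$ are bounded by those of $\theta_0$ and $P$. So the extensions in $\fa_0$ are cut out of a finite dimensional affine space by linear conditions on Laurent coefficients. By the Leibniz rule, for $\theta\in\fa_j$ the iterated brackets of length $j+1$ depend $K$-linearly on $\theta$ modulo $\fa_0$. So passing from $\fa_j$ to $\fa_{j+1}$ imposes finitely many further conditions of the same kind.
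\end{proof}

\bigskip
\section{Orthogonality to the constants}

\medskip
\subsection{The criterion}

\begin{theorem}\label{criterion}
The $\Delta$-curve $C$ is nonorthogonal to the constants if and only if one of the following holds:
\begin{itemize}
\item[(i)] $\dim_K\fv\geq2$;
\item[(ii)] $\dim_K\fv=1$ and the $1$-form dual to a generator of $\fv$ is reducible;
\item[(iii)] $\fv=0$, the restriction map $\fg\to\Der_k(K)$ is surjective, and some element of $L\setminus K$ is killed by $\fg$.
\end{itemize}
In case {\rm(iii)}, $\Const(L)\neq k$ and $\fg$ is the space of horizontal lifts.
\end{theorem}

\begin{proof}
Let $K'$ be the differential closure of $K$ and $L'=K'(C)$. Write $\fg'$ and $\fv'$ for the corresponding spaces over $K'$. By Lemma~\ref{linear}, $\fv'=\fv\otimes_KK'$. Bracketing with $\Delta$ defines commuting connections on $\fv'$, so $\fv'$ has a basis of vector fields that commute with $\Delta$. We consider the three possibilities for $\dim\fv$ in turn.

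\smallskip
{\em Suppose $\dim\fv\geq2$.} Let $\theta$ and $g\theta$ be two members of such a basis, so that $g\in L'\setminus K'$. Then $0=[\delta,g\theta]=\delta(g)\theta$ for all $\delta\in\Delta$. So $g$ is a new constant.

\smallskip
{\em Suppose $\dim\fv=1$.} Let $\theta$ be a generator of $\fv'$ commuting with $\Delta$, and $\eta$ the dual form. Reducibility is unaffected by scaling and by extension of the algebraically closed base field. So we must show that $C$ is nonorthogonal to the constants if and only if $\eta$ is reducible.

Assume first that $\Const(L')=k(C_1)\neq k$. As $\theta$ commutes with $\Delta$, it preserves $k(C_1)$, and so restricts to a nonzero rational vector field $\theta_1$ on $C_1$. If $\theta_1$ had a pole at some $c\in C_1(k)$, then $\theta$ would have poles at the points over $c$. By Lemma~\ref{horizontal} these points are not in the support of $P$, which contradicts $\theta\in\fv'$. So $\theta_1$ is regular. Hence $C_1$ has genus at most one, and the complement of the zeros of $\theta_1$ is a one-dimensional algebraic group on which $\theta_1$ is invariant. So $\eta$ is reducible.

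Assume conversely that $\eta$ is reducible. Then there is a subfield $L_0=K'(C_0)$ of $L'$, with $C_0$ a smooth projective curve, on which $\theta$ restricts to a nonzero regular vector field. We claim that each $\delta\in\Delta$ preserves $L_0$. Let $\delta^0$ be any derivation of $L'$ that agrees with $\delta$ on $K'$ and preserves $L_0$. Then $\delta=\delta^0+g\theta$ for some $g\in L'$, and $[\delta,\theta]=0$ gives $[\delta^0,\theta]=\theta(g)\theta$. So $\theta(g)\in L_0$. Let $g_0$ be the trace of $g$ to $L_0$ divided by $[L':L_0]$. As $\theta$ commutes with the trace, $\theta(g-g_0)=0$. So $g-g_0\in K'$, whence $g\in L_0$, and the claim follows.

Next, $\delta$ has no pole on $C_0$. Otherwise, in a uniformiser $u$, we would have $\delta u=bu^{-n}+\cdots$ and $\theta u=au^l+\cdots$ with $n\geq1$, $l\geq0$ and $ab\neq0$. But then
$$[\delta,\theta](u)=(l+n)ab\,u^{l-n-1}+\cdots\neq0.$$
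So by Lemma~\ref{polefree}, $C_0$ is nonorthogonal to the constants, and hence so is $C$.

\smallskip
{\em Suppose $\fv=0$.} If~(iii) holds then $L$ has a new constant, because $\Delta\subseteq\fg$. Assume conversely that $\Const(L')=k(C_1)\neq k$, and let $\varphi$ be the corresponding morphism over $K'$. We first show that $k(C_1)\subseteq L$.

For $\xi\in\Der_K(K')$, let $\xi^0$ be the extension of $\xi$ to $L'$ that kills $L$. These extensions have no poles, and they are closed under bracketing with $\Delta$ because $\Delta$ preserves $L$. So they lie in $\fg'$. So do the horizontal lifts. Hence $\xi^0-\xi^\varphi\in\fv'=0$. Thus $k(C_1)$ is killed by every $\xi^0$, which forces it to be algebraic over $L$. But $L$ is algebraically closed in $L'$, since $K$ is algebraically closed. So $k(C_1)\subseteq L$.

We now have $\Const(L)\neq k$, so $\fg$ contains the horizontal lift of each element of $\Der_k(K)$. The restriction map $\fg\to\Der_k(K)$ has kernel $\fv=0$. So $\fg$ is exactly the space of horizontal lifts, and~(iii) holds.
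\end{proof}

If $K=k$, $m=1$ and $\delta\neq0$, then $\delta\in\fv$. If moreover $\dim\fv=1$ then~(ii) is the condition in Theorem~\ref{hi}.

\medskip
\subsection{The algorithm}

\begin{theorem}\label{algorithm}
There is an algorithm which, given an explicit $K$ and a $\Delta$-curve $C$ over $K$, decides whether $C$ is orthogonal to the constants. If it is not, and $\fv=0$, the algorithm also finds a constant in $L\setminus K$.
\end{theorem}

\begin{proof}
Compute $P$, and then $\fv=\fv_r$ by Lemma~\ref{linear}. If $\dim\fv\geq2$ then $C$ is nonorthogonal to the constants. If $\dim\fv=1$ then condition~(ii) of Theorem~\ref{criterion} is decided by Lemma~\ref{abel}. So assume $\fv=0$. Then a derivation of $K$ has at most one extension in $\fa_r$.

We first reduce to finitely many variables. Write $L=K(y)$, where $y$ is a tuple of co-ordinates on an affine open subset of $C$. Choose $K_0=k(x_1,\dots,x_{n_0})^{\alg}$ such that $C$ and $y$ are defined over $K_0$ and $\delta y\in K_0(y)$ for all $\delta\in\Delta$. Choose $n\geq n_0$ such that $K_1=k(x_1,\dots,x_n)^{\alg}$ contains all derivatives of $x_1,\dots,x_{n_0}$ of order at most $r$. Put $E=K_1(y)^{\alg}$. It contains all derivatives of order at most $r$ of the elements of $K_0(y)$.

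For $i>n$, let $\theta_i$ be the extension of $\partial/\partial x_i$ to $L$ that kills $K_1(y)$. Its iterated brackets with $\Delta$ of length at most $r$ preserve $K$ and kill $K_0(y)$, so they have no poles. Hence $\theta_i\in\fa_r$.

The algorithm now proceeds as follows.
\begin{enumerate}
\item For each $i\leq n$, use Lemma~\ref{linear} to find the extension $\theta_i\in\fa_r$ of $\partial/\partial x_i$.
\item Check that $\theta_1,\dots,\theta_n$ preserve $E$ and commute on $E$.
\item Use Proposition~\ref{commuting} to find $\psi\in E\setminus k$ killed by $\theta_1,\dots,\theta_n$.
\item Check that $\delta\psi=0$ for all $\delta\in\Delta$.
\end{enumerate}
If any step fails, it answers that $C$ is orthogonal to the constants.

Suppose all the steps succeed. An element of $E\cap K=K_1$ that is killed by $\theta_1,\dots,\theta_n$ is in $k$, so $\psi\notin K$. Hence some coefficient of the minimal polynomial of $\psi$ over $L$ is a constant in $L\setminus K$.

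Suppose conversely that $C$ is nonorthogonal to the constants. By Theorem~\ref{criterion} there is a constant $g\in L\setminus K$, and the horizontal lifts lie in $\fg\subseteq\fa_r$. So step~(1) succeeds, and by uniqueness $\theta_i$ is the horizontal lift of $\partial/\partial x_i$ for every $i$, including $i>n$. As $g$ is killed by $\theta_i$ for all $i>n$, it lies in $E$. So $E=k(x_1,\dots,x_n,g)^{\alg}$, and $\theta_1,\dots,\theta_n$ are the partial derivatives with respect to $x_1,\dots,x_n$ in this transcendence basis. They preserve $E$, they commute, and their common kernel on $E$ is $k(g)^{\alg}$, which consists of constants. So the remaining steps succeed.
\end{proof}

\bigskip
\section{Applications}\label{applications}

\medskip
\subsection{Algebraic relations between solutions}
By a {\em generic solution} of $C$ we mean a $\Delta$-embedding of $L$ over $K$ into a universal domain. Two generic solutions, of $C$ and of $C'$, are algebraically dependent over $K$ exactly when they lie on a {\em correspondence}. By this we mean an irreducible curve $Z\subset C\times C'$ that dominates both factors and whose function field carries derivations extending those of both $K(C)$ and $K(C')$. The $\Delta$-curves are nonorthogonal if a correspondence exists over some extension of $K$.

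\begin{theorem}\label{relations}
Suppose $K$ is the algebraic closure of a finitely generated $\Delta$-field. Let $C$ and $C'$ be $\Delta$-curves over $K$ that are orthogonal to the constants, with polar divisors $P$ and $P'$.
\begin{itemize}
\item[(a)] There is a $\Delta$-morphism $C\to C_0$, of degree at most $\deg P$, such that two generic solutions of $C$ are algebraically dependent over $K$ if and only if they have the same image.
\item[(b)] Every correspondence between $C$ and $C'$, over any extension of $K$, is defined over $K$. The sum of their degrees over $C$ is at most $\deg P'$, and the sum of their degrees over $C'$ is at most $\deg P$.
\item[(c)] If $K$ is explicit then these correspondences can be computed. In particular one can decide whether $C$ and $C'$ are orthogonal.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\Omega=L^{\alg}$, and let $G$ be the group of $\Delta$-automorphisms of $\Omega$ over $K$. The field $K(C\times C)$ has no new constants, as $C$ is orthogonal to the constants. We use the finiteness theorem of Freitag and Moosa~\cite[Theorem~B]{FM}: an irreducible $\Delta$-variety over a finitely generated $\Delta$-field, whose $\Delta$-function field has no new constants, has only finitely many irreducible $\Delta$-subvarieties of codimension one over that field. It follows that there are only finitely many correspondences over $K$ between $C$ and itself. So there are only finitely many $\Delta$-embeddings $L\to\Omega$ over $K$.

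Their images generate a finite extension of $L$ on which $G$ acts through a finite group. Since $G$ contains $\operatorname{Gal}(\Omega/L)$, it follows that the fixed field $L_0=\Omega^G$ is a $\Delta$-subfield of $L$ of finite index, and that $G=\operatorname{Gal}(\Omega/L_0)$. Write $L_0=K(C_0)$. The $\Delta$-curve $C_0$ is orthogonal to the constants, so it has a pole by Lemma~\ref{polefree}. By Lemma~\ref{degree}, $[L:L_0]\leq\deg P$. Every $\Delta$-embedding $L\to\Omega$ over $K$ extends to an element of $G$, and so fixes $L_0$. This proves~(a).

Suppose there is a $\Delta$-embedding $\iota:K(C')\to\Omega$ over $K$. Then $\Omega$ is an algebraic closure of the image. Applying the above to $C'$, we see that the image contains $L_0$, with index at most $\deg P'$. All such embeddings are conjugate under $G$, so there are at most $\deg P'$ of them. Their number is the sum of the degrees over $C$ of the correspondences defined over $K$. The other bound follows by symmetry. The same bounds hold over the algebraic closure of any finitely generated extension of $K$. So there are only finitely many correspondences over the universal domain. They are permuted by its automorphisms over $K$, and hence are defined over $K$. This proves~(b).

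By~(b), the correspondences lie in a computable Chow variety of curves of bounded degree. There they form a finite set, defined by a formula that we can write down. Quantifier elimination in $\operatorname{DCF}_{0,m}$ is effective~\cite{Se,Mc}. So we can search for the points of this set in $K$, and recognise when all have been found.
\end{proof}

When $m=1$, geometric triviality means that these relations between pairs account for all algebraic dependence among any number of generic solutions of such equations.

\medskip
\subsection{Triangular systems}
By a {\em triangular system} over $K$ we mean a sequence $C_1,\dots,C_n$, where $C_i$ is a $\Delta$-curve over $K_{i-1}$, with $K_0=K$ and $K_i=K_{i-1}(C_i)^{\alg}$. The basic example is a Pfaffian chain
$$y_i'=R_i(t,y_1,\dots,y_i),\qquad i=1,\dots,n,$$
where the $R_i$ are rational functions with algebraic coefficients and $K=\QQ(t)^{\alg}$.

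\begin{corollary}
There is an algorithm which, given a triangular system over an explicit $K$, decides whether every $C_i$ is orthogonal to the constants, and otherwise finds the first that is not. In the former case the system has no nonconstant algebraic first integral.
\end{corollary}

\begin{proof}
If $K_{i-1}$ is explicit and $C_i$ is orthogonal to the constants, then $K_i$ has the same constants as $K_{i-1}$. Adding one element to the transcendence basis makes $K_i$ explicit. So we can apply Theorem~\ref{algorithm} to $C_1,C_2,\dots$ in turn.
\end{proof}

\medskip
\subsection{Abel equations}
The linear algebra in Theorem~\ref{criterion} can be enough by itself. We illustrate this with $m=1$.

\begin{proposition}
Suppose $a\in K$ is such that $a,a',a''$ are algebraically independent over $k$. Then $y'=y^3+a$ is orthogonal to the constants, and any two distinct solutions not in $K$ are algebraically independent over $K$.
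\end{proposition}

\begin{proof}
Here $C=\PP^1$ and $P$ is the point at infinity. An element $\theta$ of $\fa_0$ is given by a derivation $\xi$ of $K$ together with $\theta y=c_3y^3+c_2y^2+c_1y+c_0$. We compute
$$[\delta,\theta]y=-c_2y^4+(c_3'-2c_1)y^3+(c_2'+3ac_3-3c_0)y^2+(c_1'+2ac_2)y+c_0'+ac_1-\xi a.$$
Any identity satisfied by all $\theta\in\fg$ is also satisfied by $[\delta,\theta]$. Starting from $c_2=0$, we obtain in this way $c_0=ac_3$, and then by induction
$$a^{(j+1)}c_3+(2j+3)a^{(j)}c_1=\xi\big(a^{(j)}\big)\qquad\text{for all }j\geq0.$$
Since $5(a')^2-3aa''\neq0$, the cases $j=0,1$ show that $\fv=0$. The cases $j=0,1,2$ impose a nontrivial linear relation on $\xi a,\xi a',\xi a''$. So $\fg\to\Der_k(K)$ is not surjective, and Theorem~\ref{criterion} gives orthogonality. As $\deg P=1$, the last statement follows from Theorem~\ref{relations}(a), applied over the algebraic closures of the finitely generated $\Delta$-subfields of $K$ that contain $a$.
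\end{proof}

For instance, one may take $a$ to be the modular $j$-function, by Mahler's theorem~\cite{Ma}.

\appendix

\bigskip
\section{Two lemmas on abelian differentials}

\noindent
The following two lemmas assemble known results in the form used above.

\begin{lemma}\label{abel}
There is an algorithm which, given a smooth projective curve $\Gamma$ and a nonzero rational $1$-form $\eta$ on it, both defined over an explicitly given finitely generated field of characteristic zero, decides whether $\eta$ is reducible over the algebraic closure.
\end{lemma}

\begin{proof}
The form $\eta$ comes from $\GG_a$ if and only if it is exact. This is a matter of linear algebra, since the poles of $\eta$ bound those of a primitive.

If $\eta$ comes from $\GG_m$ then it has poles, all of them simple, and its residues are $cn_x$ for some scalar $c$ and coprime integers $n_x$. This can be checked. Then $\eta$ comes from $\GG_m$ if and only if $R=\sum n_xx$ is a divisor of some finite order $l$ and $\eta=\frac cl\frac{dg}g$, where $g$ has divisor $lR$. Whether $R$ has finite order is decided by the method of Risch~\cite{Ri,BD}: reduce at two places of good reduction with finite residue fields of different characteristics, and use the injectivity of reduction on torsion of order prime to the characteristic to bound $l$.

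If $\eta$ comes from an elliptic curve then it is regular. In that case view it as a form on the Jacobian $J$ of $\Gamma$, and let $J_\eta$ be the largest abelian subvariety on which it vanishes. We must decide whether $J_\eta$ has codimension one. Poonen, Testa and van Luijk~\cite{PTL} give an algorithm that computes the N\'eron--Severi group of a smooth projective variety over a finitely generated field of characteristic zero, and that terminates if the Tate conjecture for divisors holds for that variety. It holds for $\Gamma\times\Gamma$ by Faltings~\cite{Fa}. So we can compute the rank of $\End(J)$, which is two less than the Picard number of $\Gamma\times\Gamma$. By enumerating curves on $\Gamma\times\Gamma$ we then find a basis for $\End(J)\otimes\QQ$, acting faithfully on $H^0(\Gamma,\Omega^1)$. Next compute the $\QQ$-subspace of those $e$ with $e^*\eta=0$. By Poincar\'e's reducibility theorem, $J_\eta$ is the sum of the images of these $e$. So its codimension is the dimension of the common kernel of these $e^*$.
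\end{proof}

\begin{lemma}\label{lefschetz}
Let $\eta$ be a closed rational $1$-form on a smooth complex projective surface $Y$, whose polar divisor $S$ is reduced. Let $\Gamma$ be a smooth very ample curve, meeting $S$ transversally at smooth points, with $\eta|_\Gamma\neq0$. Then $\eta$ is reducible if and only if $\eta|_\Gamma$ is.
\end{lemma}

\begin{proof}
One direction is clear. Suppose $\eta|_\Gamma$ is the pull-back of $dz$ on $G=\CC/\Lambda$. As $\eta|_\Gamma$ has at most simple poles it is not exact, so $G$ is $\GG_m$ or an elliptic curve. By the Zariski--Lefschetz theorem~\cite{FL}, $\pi_1(\Gamma\setminus S)\to\pi_1(Y\setminus S)$ is surjective. (This holds for general $\Gamma$, and hence by isotopy for every $\Gamma$ as in the statement.) So the periods of $\eta$ lie in $\Lambda$, and integration defines a holomorphic map $g:Y\setminus S\to G$ with $g^*dz=\eta$.

Being closed, $\eta$ is logarithmic at the smooth points of $S$, with a nonzero constant residue along each component. If $G$ is elliptic then $\eta|_\Gamma$ has no residues, so $S$ is empty and $g$ is algebraic. If $G=\GG_m$ then $g$ is meromorphic at the smooth points of $S$. It is therefore meromorphic on $Y$, and so rational.
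\end{proof}

\end{document}
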